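\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}

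\begin{document}
\title{Finite syzygy type and infinitely near points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a Cohen-Macaulay local ring of dimension at least two, of any characteristic and with any residue field. We prove that the high syzygies of all finitely generated $R$-modules involve only finitely many indecomposable modules if and only if just finitely many infinitely near points of $R$ are singular and all of them have minimal multiplicity. It follows that the singular Gorenstein rings of finite Cohen-Macaulay type in these dimensions are exactly the double points resolved by blowing up closed points. Finally, we show that from dimension four on the Gorenstein hypothesis can be omitted.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a Cohen-Macaulay local ring of dimension $d$. A maximal Cohen-Macaulay (MCM) module $M$ needs at most $e(M)$ generators, where $e$ denotes multiplicity. So it has an MCM companion $N$, defined by an exact sequence
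\begin{equation}\label{companion}
0 \longrightarrow N \longrightarrow R^{e(M)} \longrightarrow M \longrightarrow 0 .
\end{equation}
Passing from $M$ to $N$ keeps the rank under control and changes the sign of the class modulo $[R]$. Dao and Kurano \cite{DK} deduced from this that, over a domain admitting an alteration, the MCM modules of a given rank fall into finitely many numerical classes.

We ask when repeated passage to syzygies leaves only finitely many modules up to isomorphism. One says that $R$ has \emph{finite syzygy type} if, for some $n$, the $n$-th syzygies of finitely generated modules have only finitely many indecomposable summands in total. For Gorenstein rings this is the same as \emph{finite Cohen-Macaulay type}, that is, having finitely many indecomposable MCM modules. In general it is much weaker.

For example, take the ring defined by the $2\times2$ minors of a generic $2\times3$ matrix. It has infinite Cohen-Macaulay type \cite{AR}. We shall see that every high syzygy over it is nevertheless a summand of a sum of copies of one module, the fourth syzygy of the residue field. The reason is that the ring has minimal multiplicity and its blow-up is regular.

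For $d\ge2$, rings of finite syzygy type have been identified in two main situations. Complete singular Gorenstein rings containing their algebraically closed residue field have this property exactly when they are simple hypersurface singularities \cite{H,Kn,BGS,GK}. For complete normal surface singularities with algebraically closed residue field, the property amounts to rationality \cite{IW,DITV,DKLO}. In higher dimension it forces an isolated singularity \cite{DKLO}, and sufficient conditions are given in \cite{M1,M2}.

Our main result, Theorem~\ref{main}, gives the answer for all $d\ge 2$: \emph{$R$ has finite syzygy type if and only if only finitely many of its infinitely near points are singular, and all of these have minimal multiplicity.} In particular, it determines the Gorenstein rings of finite Cohen-Macaulay type and dimension at least two, including those of mixed characteristic or with imperfect residue field (Corollary~\ref{gor}).

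The main technical result is Theorem~\ref{blowup}. Over a ring of minimal multiplicity, the estimate behind (\ref{companion}) is an equality for every syzygy of an MCM module. In Section~\ref{secblow} we show that in this extremal case the sequence lifts to the blow-up of the maximal ideal. A high syzygy is then controlled by its stalks at the singular points of the blow-up, together with the syzygies of the residue field. In Section~\ref{secfin} we prove that minimal multiplicity is necessary, which lets us iterate.

In Section~\ref{secCM} we remove the Gorenstein hypothesis from Corollary~\ref{gor} when $d\ge4$. One step there resembles the numerical side of the argument in \cite{DK}: syzygies reverse the first Chern class, while ranks stay positive. Their finiteness theorem itself is not needed in this paper. Finally, Section~\ref{secex} contains examples.

\section{Notation and preliminary results}

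Throughout, $(R,\m,k)$ is a Cohen-Macaulay local ring of dimension $d\ge2$ and embedding dimension $v$. Modules are finitely generated. We write $\mu(M)$ for the minimal number of generators, $\Omega^nM$ for the $n$-th syzygy in a minimal free resolution, and $M^*=\Hom_R(M,R)$. The class of direct summands of finite sums of copies of $G$ is denoted by $\add G$. It contains only finitely many indecomposable modules \cite[Chapter~2]{LW}. So $R$ has finite syzygy type if and only if there are $n$ and $G$ with $\Omega^nL\in\add G$ for all $L$.

\begin{Theorem}[{\cite[Theorems 1.1 and 1.2]{DKLO}}]\label{dklo}
The ring $R$ has finite syzygy type, respectively finite Cohen-Macaulay type, if and only if its completion $\widehat R$ does. In either case $\widehat R$, and hence $R$, is regular on the punctured spectrum.
\end{Theorem}

Both properties also pass from a complete ring $R$ to its strict henselization. Indeed, a module over the latter is extended from a module $M$ over a finite \'etale local $R$-algebra $R_1$, and $M$ is a summand of $R_1\otimes_RM$ by separability. Therefore, when studying the multiplicity or the Gorenstein property of such a ring, we may assume that it is a complete normal domain with infinite residue field.

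If $k$ is infinite, a \emph{general} element of a module $P$ is one whose class lies in a suitable non-empty Zariski open subset of $P/\m P$. A general element avoids any given finite set of proper submodules.

Let $R$ be complete of finite syzygy type. The sets of isomorphism classes of non-free indecomposable summands of $n$-th syzygies decrease with $n$ and are eventually finite. We denote their eventual value by $\cS(R)$ and its cardinality by $\nu(R)$. For a ring that is not complete we put $\nu(R)=\nu(\widehat R)$. Note that $\nu(R)=0$ if and only if $R$ is regular.

The \emph{infinitely near points} of $R$ are $R$ itself, the local rings at the closed points of the blow-up of $\m$, the local rings at the closed points of their blow-ups, and so on. Those of $R$ and of $\widehat R$ correspond bijectively and have the same completions. Those of a regular ring are regular.

One always has $e(R)\ge v-d+1$, and $R$ has \emph{minimal multiplicity} if equality holds. An MCM module $M$ is \emph{Ulrich} if $\mu(M)=e(M)$ \cite{BHU}. If $k$ is infinite and $(\underline x)$ is a minimal reduction of $\m$, these conditions read $\m^2=(\underline x)\m$ and $\m M=(\underline x)M$.

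Suppose that $R$ has minimal multiplicity. Then $\gr_\m R$ is Cohen-Macaulay \cite{S}. Moreover, $\Omega M$ is Ulrich for every MCM module $M$ (see \cite{KT}). To see this, let $F\to M$ be a minimal free cover. Then $\Omega M/(\underline x)\Omega M$ embeds in $\m F/(\underline x)F$, which is killed by $\m$. In particular, $\Omega^{d+1}L$ is Ulrich for every module $L$.

\section{On syzygies and the blow-up}\label{secblow}

In this section $R$ is singular and has minimal multiplicity. Let $\pi:Y\to\Spec R$ be the blow-up of $\m$, let $E$ be the exceptional divisor, and put $\OO(1)=\m\OO_Y$. All closed points of $Y$ lie on $E$, and $H^i(Y,\cF)=0$ for $i\ge d$ and every coherent sheaf $\cF$.

For a module $M$, let $M^\sharp$ be the quotient of $\pi^*M$ by its sections supported on $E$. This is the sheaf associated with $\bigoplus_j\m^jM$. Put $\m^j=R$ for $j\le0$. The first lemma is a local form of the familiar vanishing for Ulrich sheaves \cite{ES}.

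\begin{Lemma}\label{coh}
Assume either that $M$ is Ulrich and $j\ge1-d$, or that $M=R$ and $j\ge2-d$. Then the stalks of $M^\sharp$ are MCM, and
\[
H^0(Y,M^\sharp(j))=\m^jM,\qquad H^i(Y,M^\sharp(j))=0\quad(i>0).
\]
\end{Lemma}

\begin{proof}
By flat base change we may assume that $k$ is infinite. A minimal reduction $(\underline x)$ defines a finite map $E\to\mathbb P^{d-1}_k$. The module $\gr_\m M$ is free over $k[\underline x]$, with generators of degree $0$ in the first case and of degrees $0$ and $1$ in the second. Hence $M^\sharp|_E$ has MCM stalks, and so does $M^\sharp$.

The direct image of $M^\sharp|_E$ on $\mathbb P^{d-1}_k$ is a sum of copies of $\OO$, respectively of $\OO$ and $\OO(-1)$. So, for $j$ in the given range, $M^\sharp(j)|_E$ has no higher cohomology and its module of sections is $\m^jM/\m^{j+1}M$. The formulas hold for $j\gg0$ by Serre's theorems. They follow by descending induction from the sequences
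\[
0\to M^\sharp(j+1)\to M^\sharp(j)\to M^\sharp(j)|_E\to0 . \qedhere
\]
\end{proof}

In particular, the local ring $\OO_q$ at a closed point $q\in Y$ is Cohen-Macaulay of dimension $d$.

A coherent sheaf $\cF$ is \emph{$0$-regular} if $H^i(Y,\cF(-i))=0$ for all $i>0$. It is then globally generated, by the Castelnuovo--Mumford lemma. If in addition $\cF$ has no local sections supported on $E$, then $\cF=M^\sharp$ for $M=H^0(Y,\cF)$, since $\pi^*M\to\cF$ is onto and is bijective off $E$. We call the modules $M$ obtained in this way \emph{linear}. By Lemma~\ref{coh}, Ulrich modules are linear. So is $\m$, with $\m^\sharp=\OO(1)$.

For an Ulrich module, the next lemma lifts (\ref{companion}) to $Y$.

\begin{Lemma}\label{lift}
If $M$ is linear, then so is $\Omega M$, and there is an exact sequence
\[
0\to(\Omega M)^\sharp(-1)\to\OO_Y^{\mu(M)}\to M^\sharp\to0 .
\]
\end{Lemma}

\begin{proof}
Let $F\to M$ be a minimal free cover and let $\cK$ be the kernel of $F\otimes\OO_Y\to M^\sharp$. This map is onto on global sections and $H^1(Y,\OO_Y)=0$, so $H^1(Y,\cK)=0$. For $i\ge2$, both $H^{i-1}(Y,M^\sharp(1-i))$ and $H^i(Y,\OO(1-i))$ vanish, and hence so does $H^i(Y,\cK(1-i))$. Thus $\cK(1)$ is $0$-regular. Its module of sections is $\m F\cap\Omega M=\Omega M$.
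\end{proof}

Consequently, the minimal free resolution $F_\bullet$ of a linear module $M$ gives exact sequences
\begin{equation}\label{res}
0\to(\Omega^nM)^\sharp(-n)\to F_{n-1}\otimes\OO(1-n)\to\cdots\to F_0\otimes\OO_Y\to M^\sharp\to0 .
\end{equation}
Taking $M=\m$, we see that $(\Omega^nk)^\sharp$ is a non-zero locally free sheaf for all $n\ge1$.

\begin{Lemma}\label{stalk}
Let $q\in Y$ be a closed point and $L$ an $\OO_q$-module. There is a linear module $M$ such that, for all $n\ge0$, the stalk $(\Omega^nM)^\sharp_q$ is the direct sum of $\Omega^{n+1}_{\OO_q}L$ and a free module.
\end{Lemma}

\begin{proof}
The module $\Omega_{\OO_q}L$ is the stalk of a coherent subsheaf $\cF$ of a free sheaf. Take $M=H^0(Y,\cF(j))$ with $j\gg0$ and use (\ref{res}).
\end{proof}

Let $\eta_M\in\Ext^d_Y(M^\sharp,(\Omega^dM)^\sharp(-d))$ be the class of (\ref{res}) for $n=d$.

\begin{Proposition}\label{key}
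Let $M$ and $N$ be Ulrich modules. The map
\[
\delta:\Hom_R(\Omega^dM,N)\longrightarrow\Ext^d_Y(M^\sharp,N^\sharp(-d)),\qquad \varphi\mapsto\varphi^\sharp(-d)\circ\eta_M
\]
is surjective. Every map in its kernel factors through a module in $\add(R\oplus\Omega^dk)$.
\end{Proposition}

\begin{proof}
Put $\cK_i=(\Omega^iM)^\sharp(-i)$. The source of $\delta$ is $\Hom_Y(\cK_d,N^\sharp(-d))$. Up to sign, $\delta$ is the composite of the connecting maps
\[
\Ext^{i-1}_Y(\cK_{d-i+1},N^\sharp(-d))\to\Ext^i_Y(\cK_{d-i},N^\sharp(-d))\qquad(1\le i\le d).
\]
The cokernel of the $i$-th map embeds in $\Ext^i_Y(F_{d-i}\otimes\OO(i-d),N^\sharp(-d))$. This is a sum of copies of $H^i(Y,N^\sharp(-i))=0$. So $\delta$ is onto.

Now twist (\ref{res}), with $n=d$, by $\OO(1)$. By Lemma~\ref{coh} no term has higher cohomology, and the global sections form the exact sequence
\[
0\to\Omega^dM\to F_{d-1}\to\cdots\to F_1\to\m F_0\to\m M\to0 .
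\]
Also $\mathbf R\Gamma(Y,N^\sharp(1-d))=N$. Hence $\mathbf R\Gamma$ sends the twist of $\delta(\varphi)$ to the image of the class $[\varphi]\in\Ext^d_R(M,N)$ in $\Ext^d_R(\m M,N)$.

If $\delta(\varphi)=0$, it follows that $[\varphi]$ comes from $\Ext^d_R(M/\m M,N)$. This says that $\varphi$ factors through $\Omega^d(M/\m M)\oplus F_{d-1}$.
\end{proof}

We can now prove our main technical result. For rational surface singularities, a related comparison between modules and the singular points of a partial resolution is made in \cite{KIWY}.

\begin{Theorem}\label{blowup}
Let $\Sigma$ be the set of singular closed points of $Y$. Then $R$ has finite syzygy type if and only if $\Sigma$ is finite and $\OO_q$ has finite syzygy type for every $q\in\Sigma$. In that case
\[
\sum_{q\in\Sigma}\nu(\OO_q)<\nu(R).
\]
\end{Theorem}

\begin{proof}
By Theorem~\ref{dklo} we may assume that $R$ is complete.

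Suppose that all $n$-th syzygies over $R$ lie in $\add G$. By Lemma~\ref{stalk}, all $(n+1)$-st syzygies over $\OO_q$ lie in $\add G^\sharp_q$. So $\OO_q$ has finite syzygy type for every closed point $q$. By Theorem~\ref{dklo}, the singular locus of $Y$ consists of closed points. It is closed because $Y$ is excellent, so it is finite.

For the rest of the proof, assume that $\Sigma$ is finite and that each $\OO_q$ has finite syzygy type. Then $Y$ is regular outside $\Sigma$. If $M$ is Ulrich, $M^\sharp$ is therefore locally free outside $\Sigma$. Since cohomology vanishes in degrees $\ge d$, the local-to-global spectral sequence gives
\begin{equation}\label{local}
\Ext^d_Y(M^\sharp,\cF)\simeq\bigoplus_{q\in\Sigma}\Ext^d_{\OO_q}(M^\sharp_q,\cF_q)
\end{equation}
for every coherent sheaf $\cF$.

We first show that $R$ has finite syzygy type. Choose $n$ and modules $G_q$, for $q\in\Sigma$, such that $\add G_q$ contains all $n$-th syzygies over $\OO_q$. Lemma~\ref{stalk}, applied to $G_q$, gives a linear module $M(q)$. Put
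\[
G=\Omega^{d+1}k\oplus\bigoplus_{q\in\Sigma}\Omega^{d+1}M(q).
\]
This is an Ulrich module, and $\add G^\sharp_q$ contains $\OO_q$ and all $(n+d+2)$-nd syzygies over $\OO_q$.

Let $L$ be any $R$-module and put $M=\Omega^{n+d+2}(\Omega^{d+1}L)$. By (\ref{res}), $M^\sharp_q\in\add G^\sharp_q$ for $q\in\Sigma$. So for a suitable finite sum $H$ of copies of $G$ there are maps
\[
\alpha_q:M^\sharp_q\to H^\sharp_q,\qquad\beta_q:H^\sharp_q\to M^\sharp_q,\qquad\beta_q\alpha_q=1 .
\]
By (\ref{local}) and Proposition~\ref{key}, there are $a:\Omega^dM\to\Omega^dH$ and $b:\Omega^dH\to\Omega^dM$ such that, omitting twists,
\[
a^\sharp\eta_M=\eta_H\alpha_q\quad\text{and}\quad b^\sharp\eta_H=\eta_M\beta_q
\]
at each $q\in\Sigma$. Then $b^\sharp a^\sharp\eta_M=\eta_M\beta_q\alpha_q=\eta_M$ at each $q$, so $\delta(1-ba)=0$ by (\ref{local}). By Proposition~\ref{key}, the identity of $\Omega^dM$ factors through a module in $\add(R\oplus\Omega^dk\oplus\Omega^dG)$. Hence $\Omega^{n+3d+3}L=\Omega^dM$ lies in this class, which does not depend on $L$.

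It remains to prove the inequality. Write $\underline{\End}$ for endomorphisms modulo those factoring through free modules. Let $M$ be Ulrich and $N=\Omega^dM$. We claim that
\begin{equation}\label{onto}
\End_R(N)\longrightarrow\prod_{q\in\Sigma}\underline{\End}_{\OO_q}(N^\sharp_q)
\end{equation}
is onto. Given endomorphisms $\theta_q$ of the stalks, (\ref{local}) and Proposition~\ref{key} provide $\varphi$ with $(\varphi^\sharp-\theta_q)\eta_M=0$ at each $q$. Then $\varphi^\sharp_q-\theta_q$ extends to the next term of (\ref{res}), which is free. This proves the claim.

Surjectivity of (\ref{onto}) passes to summands, so it holds for every $N\in\cS(R)$. For such $N$ the ring $\End_R(N)$ is local. The target of (\ref{onto}) is thus zero or local. It has finite length, so it is unchanged by completion. Hence the completed stalks of $N^\sharp$ have, taken together, at most one non-free indecomposable summand. They have none if $N$ is a summand of a syzygy of $k$, and $\cS(R)$ contains such an $N$ because $R$ is singular.

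It now suffices to show that every $X\in\cS(\widehat\OO_q)$ is a summand of the completion of $N^\sharp_q$ for some $N\in\cS(R)$. Over an isolated singularity, every MCM module is, up to free summands, a summand of the $d$-th syzygy of a module of finite length \cite[Section~2]{T}. So for arbitrarily large $i$, the module $X$ is a summand of the completion of $\Omega^{i+1}_{\OO_q}L$ for some $L$ of finite length. Lemma~\ref{stalk} and the Krull--Schmidt theorem finish the proof.
\end{proof}

\section{On finiteness of syzygy type}\label{secfin}

In this section we answer the following:

\begin{Question}
Which Cohen-Macaulay local rings of dimension at least two have finite syzygy type?
\end{Question}

To apply Theorem~\ref{blowup} we must know that such rings have minimal multiplicity. For standard graded rings of finite Cohen-Macaulay type this follows from the classification of Eisenbud and Herzog \cite{EH}, who used syzygies of general points. We use a general curve section instead. The device of extracting finitely many ideals from finitely many modules goes back to \cite{BGS}, and the splitting in Step~3 below is Nagata's \cite[Section~27]{N}.

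\begin{Proposition}\label{minmult}
If $R$ has finite syzygy type, then $R$ has minimal multiplicity.
\end{Proposition}

\begin{proof}
We may assume that $R$ is a complete normal domain and $k$ is infinite. Put $c=d-1$.

For a module $L$, let $\fa(L)$ be the ideal of all $r\in R$ such that $r\cdot1_L$ factors through a perfect complex in the derived category. We have $\fa(\Omega L)=\fa(L)$ and $\fa(L\oplus L')=\fa(L)\cap\fa(L')$. So only finitely many such ideals occur, and a general $x\in\m$ lies in none of those that fail to contain $\m$. For such $x$ and every module $L$,
\begin{equation}\label{ann}
xL=0\ \Longrightarrow\ \m\subset\fa(L).
\end{equation}

\emph{Step 1: choice of a curve.} Write $R=S/I$, where $S$ is regular with regular system of parameters $y=z_0,z_1,\dots,z_{v-1}$. Let $\overline Y$ be the normalized blow-up of $\m$ and $\overline E$ its closed fibre, which has dimension $c$. We choose $y$ so that it generates $\m\OO_{\overline Y}$ at the generic points of $\overline E$.

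The normalization $A$ of $R[\m/y]$ is an affine chart of $\overline Y$. Present it as $A=S[t_1,\dots,t_r]/\fp$ with $t_i\mapsto z_i/y$ for $i<v$. Put $g_i=yt_i-z_i\in\fp$ for $1\le i<v$, and let
\[
\Lambda=\bigl(\fp/(\fp^2+IS[t])\bigr)/(\text{$A$-torsion}).
\]
This $A$-module has rank $r$. Let $E^\circ$ be the open set of points of $\overline E\cap\Spec A$ at which $A$ is regular and $\Lambda$ is free. It is dense in $\overline E$ because $A$ is normal.

Let $q\in E^\circ$ have residue field $\kappa(q)$. Then $\fp\otimes\kappa(q)$ has dimension $\operatorname{ht}\fp=r+v-d$. The $g_i$ are independent in this space, since they are part of a regular system of parameters of $S[t]_q$. As $\Lambda\otimes\kappa(q)$ is a quotient of dimension $r$, the $g_i$ span a subspace of it of dimension at least $(v-1)-(v-d)=c$.

For a $c\times v$ matrix $(a_{ji})$ over $S$, put
\[
x_j=\sum_{i=0}^{v-1}a_{ji}z_i,\qquad \ell_j=a_{j0}+\sum_{i=1}^{v-1}a_{ji}t_i,\qquad h_j=\sum_{i=1}^{v-1}a_{ji}g_i .
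\]
Thus $x_j=y\ell_j-h_j$. For a general matrix the following hold.
\begin{itemize}
\item[(a)] $x_1$ satisfies (\ref{ann}), and $x_1,\dots,x_c,y$ are independent modulo $\m^2$.
\item[(b)] The sections $x_j$ of $\m\OO_{\overline Y}$ have finitely many common zeros on $\overline E$, and all of them lie in $E^\circ$.
\item[(c)] At each such zero $q$, the $h_j$ are independent in $\Lambda\otimes\kappa(q)$.
\end{itemize}
Only (c) needs proof. Fix a point $q$ of $E^\circ$ over $\overline k$. The conditions $\ell_j(q)=0$ determine the residues of the $a_{j0}$ and leave the other $c(v-1)$ entries free. By the previous paragraph, independence fails on a proper closed subset of these. As $q$ varies, the bad matrices form a constructible set of dimension at most $c+c(v-1)-1<cv$. This proves (c).

\emph{Step 2: the proper transform.} Put $C=R/(x_1,\dots,x_c)$ and $B=A/(\ell_1,\dots,\ell_c)$. By (b), the zero scheme of the sections $x_j$ on $\overline Y$ is finite over $R$ and lies in $\Spec A$. So it equals $\Spec B$. At each maximal ideal of $B$, the ring $A$ is regular of dimension $d$ and $\ell_1,\dots,\ell_c,y$ is a system of parameters, hence a regular sequence.

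Since $\overline Y\to\Spec R$ is an isomorphism off $\overline E$, the elements $x_1,\dots,x_c,y$ form a system of parameters of $R$, and
\[
C\subset B\subset C[1/y],\qquad \m B=yB .
\]

Let $J$ be the kernel of $R[t]\to B$. Its preimage $\widetilde J=\fp+(\ell_1,\dots,\ell_c)$ in $S[t]$ is locally generated by a regular sequence made of generators of $\fp$ and the $\ell_j$. Hence
\[
\widetilde J/\widetilde J^2=(\fp/\fp^2\otimes_AB)\oplus\bigoplus_jB\ell_j .
\]
Projection to the first summand induces a map $J/J^2\to\Lambda\otimes_AB$ with $x_j\mapsto-h_j$. The target is a projective $B$-module. By (c), the $x_j$ form a basis of a free direct summand of $J/J^2$.

\emph{Step 3: a splitting.} Put $P=R[t]$. The object $B\otimes^{\mathbf L}_PP/(x_1)$ is represented by the complex $J/x_1J\to P/(x_1)$. The kernel of this map is $(x_1)/x_1J\simeq B$, and it splits off by Step~2. So the object is isomorphic to $B\oplus B[1]$.

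The same argument applies to $x_2\in J/(x_1)$, and so on. We conclude that $B$ is a direct summand of $B\otimes^{\mathbf L}_PC[t]=B\otimes^{\mathbf L}_RC$ in the derived category of $C$.

\emph{Step 4: traces.} By (\ref{ann}), $y\cdot1_B$ factors through a perfect $R$-complex. Tensoring with $C$ and using Step~3, we obtain a perfect $C$-complex $\Pi$ and morphisms $\sigma:B\to\Pi$ and $\gamma:\Pi\to B$ with $\gamma\sigma=y$.

For $b\in B$, the endomorphism $\sigma b\gamma$ of $\Pi$ has a trace in $C$. After inverting $y$, the module $B$ becomes free of rank one, so this trace equals the trace of $b\gamma\sigma$, which is $by$. Thus $yB\subset C$.

Now $yB$ is a proper ideal of $C$ containing $\m C$, so $\m C=yB$. Therefore $\m^2C=y\m C$, and $e(R)\le\operatorname{length}(C/yC)=v-d+1$.
\end{proof}

\begin{Theorem}\label{main}
Let $R$ be a Cohen-Macaulay local ring of dimension at least two. The following are equivalent.
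\begin{enumerate}
\item $R$ has finite syzygy type.
\item Only finitely many infinitely near points of $R$ are singular, and each of them is Cohen-Macaulay of minimal multiplicity.
\end{enumerate}
In this case, the number of singular infinitely near points is at most $\nu(R)$.
\end{Theorem}

\begin{proof}
Everything is clear if $R$ is regular, so let $R$ be singular.

Assume (1). By Proposition~\ref{minmult}, $R$ has minimal multiplicity. By Theorem~\ref{blowup}, its blow-up has finitely many singular closed points $q$, their local rings satisfy (1), and $\sum_q\nu(\OO_q)<\nu(R)$. Induction on $\nu$ gives (2) and the bound.

Assume (2). The local rings at the finitely many singular closed points of the blow-up satisfy (2) with fewer singular infinitely near points. By induction they satisfy (1), and so does $R$ by Theorem~\ref{blowup}.
\end{proof}

We call $R$ an \emph{absolutely isolated double point} if $\widehat R$ is a hypersurface of multiplicity two and only finitely many infinitely near points of $R$ are singular.

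\begin{Corollary}\label{gor}
A Gorenstein local ring of dimension at least two has finite Cohen-Macaulay type if and only if it is regular or an absolutely isolated double point.
\end{Corollary}

\begin{proof}
Over a Gorenstein ring, every MCM module is, up to free summands, an $n$-th syzygy for every $n$. So finite Cohen-Macaulay type and finite syzygy type agree. A Gorenstein ring has minimal multiplicity exactly when its completion is a hypersurface of multiplicity at most two, and this condition is inherited by infinitely near points. Now apply Theorem~\ref{main}.
\end{proof}

\begin{Corollary}
If $R$ has finite syzygy type, then finitely many blow-ups of closed points give a resolution $\rho:Z\to\Spec R$ with $\mathbf R\rho_*\OO_Z=\OO_{\Spec R}$. For $d=2$, finite syzygy type is equivalent to being a rational singularity.
\end{Corollary}

\begin{proof}
Blow up the singular infinitely near points in turn, and apply Lemma~\ref{coh} with $j=0$ to the structure sheaf at each step. Conversely, a rational surface singularity is resolved by finitely many point blow-ups, and its infinitely near points are rational \cite{L}. They therefore have minimal multiplicity \cite{LT}.
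\end{proof}

\section{On finite Cohen-Macaulay type in dimension at least four}\label{secCM}

The Gorenstein hypothesis in Corollary~\ref{gor} is needed when $d=2$ or $3$ \cite{AR}. Here we show, again without restriction on the characteristic or the residue field, that it is superfluous when $d\ge4$. For standard graded rings see \cite{EH}.

We write $\omega$ for the canonical module and $\tr\omega=\sum_{f\in\omega^*}f(\omega)$ for its trace ideal. Over a normal domain, $c_1(M)$ is the first Chern class in the divisor class group, as in \cite{DK}, and $K=c_1(\omega)$.

\begin{Lemma}\label{even}
If $R$ is complete of finite Cohen-Macaulay type and $d$ is even, then $K$ is torsion.
\end{Lemma}

\begin{proof}
Let $M$ be a non-free indecomposable MCM module. Its Auslander--Reiten translate $\tau M$ is an indecomposable MCM module of the form $\Hom_R(X,\omega)$, where $X$ agrees with $\Omega^{d-2}(M^*)$ up to free summands \cite[Chapter~3]{Y}. Taking a dual or a syzygy changes the sign of $c_1$, so $c_1(X)=-c_1(M)$. Hence
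\[
c_1(\tau M)=c_1(M)+(\rank\tau M)K .
\]
Thus $c_1(\tau^j\omega)=\bigl(\sum_{i=0}^j\rank\tau^i\omega\bigr)K$ as long as $\tau^j\omega$ is defined. The sequence $\tau^j\omega$ either reaches $R$ or repeats. In both cases a positive multiple of $K$ vanishes.
\end{proof}

\begin{Lemma}\label{nG}
Let $R$ be complete, non-Gorenstein and of minimal multiplicity, with $k$ infinite, $d\ge3$ and $\tr\omega=\m$. Let $f\in\omega^*$ be general, and put $D=R/f(\omega)$ and $\fb=\omega^*/Rf$.
\begin{enumerate}
\item The maps $f:\omega\to R$ and $\omega/\m\omega\to\m/\m^2$ are injective.
\item $\fb$ is an MCM $D$-module with $\mu(\fb)\le2$.
\item $\Ext^1_R(\omega,R)=0$, unless $d=3$ and $\mu(\fb)=1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Take a minimal reduction $(x_1,\dots,x_{d-1},y)$ of $\m$ and put $C=R/(x_1,\dots,x_{d-1})$. Then $B=y^{-1}\m C$ is a semilocal ring. Since $\tr\omega=\m$, for each maximal ideal $\mathfrak q$ of $B$ the $f$ with $f(\omega)C\subset y\mathfrak q$ form a proper submodule of $\omega^*$. So for general $f$, the ideal $I=f(\omega)C$ satisfies $IB=yB$.

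The surjection $\omega\otimes C\to I$ is then bijective, as both modules are MCM over $C$ of the same multiplicity. Hence $f$ is injective. Also $\m I=y^2B=\m^2C$, so $\omega/\m\omega=I/\m I$ embeds in $\m C/\m^2C$. This proves (1).

(2) Since $\mu(\omega)=v-d$, the Cohen-Macaulay ring $D$ has dimension $d-1$ and embedding dimension $d$. Write $D=S/(\Phi)$ with $(S,\n)$ regular and $\Phi\in\n^2$.

Over the total quotient ring $Q$ of $D$, the modules $\omega$ and $\omega^*$ become free of rank one. Choose dual bases. The image of $\omega$ in $Q$ is a fractional ideal $\fa$. The image of $\omega^*$ is $\fb$, because $g(\omega)\subset f(\omega)$ forces $g\in Rf$. We have $\fa\fb=\m D$. The sequence
\begin{equation}\label{b}
0\to R\to\omega^*\to\fb\to0
\end{equation}
shows that $\depth\fb\ge2$.

Choose generators $a_i$ of $\fa$ and $b_j$ of $\fb$ that are units of $Q$, and lift $a_ib_j$ to $u_{ij}\in\n$. The linear parts of the $u_{ij}$ span $\n/\n^2$.

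Suppose first that the matrix of linear parts has rank one. It is then the product of a column and a row, one of which has constant entries. So either $a_i\fb=\m D$ for some $i$, or $\fa b_j=\m D$ for some $j$. The first case is impossible, since $\m D$ has depth one. In the second, $\m\fb=b_j\m D$. As $\depth D\ge2$, we have $\m D:_Q\m D=D$, and so $\fb=Db_j$.

Otherwise, after renumbering, $u_{11}u_{22}-u_{12}u_{21}\notin\n^3$. This element lies in $(\Phi)$, so it generates $(\Phi)$. Since $u_{11}$ is regular on $D$, the pair $u_{11},u_{12}$ is a regular sequence in $S$. It follows that $(u_{11},u_{12})D$ is MCM over $D$ and that
\[
u_{11}D:_Du_{12}=(u_{11},u_{21})D .
\]
The last equality says that $D:_Q(b_1,b_2)=(a_1,a_2)$. Symmetrically, $D:_Q(a_1,a_2)=(b_1,b_2)$. As $\fa\fb\subset D$, we get $\fb=(b_1,b_2)\simeq(u_{11},u_{12})D$ and $\fa=D:_Q\fb$. This proves (2).

(3) The module $\Ext^1_R(\omega,R)$ has finite length. Counting depths in the dual of $0\to\Omega\omega\to F\to\omega\to0$ shows that it vanishes once $\depth\omega^*\ge3$. By (\ref{b}), this inequality holds if $d\ge4$.

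Let $d=3$ and $\mu(\fb)=2$. By (\ref{b}), $\Ext^1_R(\omega^*,\omega)$ is the cokernel of the connecting map $\omega\to\Ext^1_R(\fb,\omega)$. The sequence $0\to\omega\to R\to D\to0$ identifies the target with $\Hom_D(\fb,D)=D:_Q\fb$. Evaluation at $w\in\omega$ maps (\ref{b}) to this sequence, so the connecting map sends $w$ to its image in $\fa$. It is onto because $\fa=D:_Q\fb$. By local duality $\depth\omega^*=3$.
\end{proof}

\begin{Theorem}\label{CM}
A Cohen-Macaulay local ring of dimension $d\ge4$ has finite Cohen-Macaulay type if and only if it is regular or an absolutely isolated double point.
\end{Theorem}

\begin{proof}
By Corollary~\ref{gor}, it suffices to rule out a non-Gorenstein ring $R$ of finite Cohen-Macaulay type. We may assume that $R$ is complete and $k$ is infinite. Then $R$ is an isolated singularity, and it has minimal multiplicity by Proposition~\ref{minmult}.

Let $L$ be $R$ or $\omega$. For $f\in L^*$ and a module $N$, define $f_N:N\to\Hom_R(L,N)$ by $f_N(z)(l)=f(l)z$. Let $\fa_L(N)\subset L^*$ be the submodule of all $f$ such that $f_N$ factors through a free module. As $N$ runs over the MCM modules, only finitely many submodules occur. If $N$ is a submodule of a free module $F$ and $f(L)F\subset N$, then $f\in\fa_L(N)$. So for a general element $f$ of a submodule $P\subset L^*$, and any MCM submodule $N$ of a free module $F$,
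\begin{equation}\label{tw}
f(L)F\subset N\ \Longrightarrow\ P\subset\fa_L(N).
\end{equation}

\emph{Step 1: a hyperplane section.} Let $x\in\m$ be general, and put $R'=R/(x)$ and $\omega'=\omega/x\omega$. We detect $\tr\omega'$ through an annihilator of $\Ext$, as in \cite{DKT}. Dualizing a free cover of $\omega'$ into $\omega'$ gives a sequence
\[
0\to R'\to(\omega')^{\mu(\omega)}\to X\to0
\]
with $X$ MCM over $R'$. By (\ref{tw}) with $L=R$ and $P=\m$, the ideal $\m$ kills
\[
\Ext^1_R(\Omega_RX,R)=\Ext^2_R(X,R)\simeq\Ext^1_{R'}(X,R').
\]
So multiplication on $R'$ by any element of $\m$ extends to $(\omega')^{\mu(\omega)}$. Hence $\tr\omega'=\m R'$, and Lemma~\ref{nG} applies to $R'$.

If $\Ext^1_{R'}(\omega',R')=0$, then Nakayama's lemma gives $\Ext^1_R(\omega,R)=0$, and therefore
\begin{equation}\label{restrict}
\omega^*/x\omega^*\simeq\Hom_{R'}(\omega',R').
\end{equation}

\emph{Step 2: the case $d=4$.} Consider a torsion line bundle on the punctured spectrum of a Cohen-Macaulay local ring of dimension $n\ge2$. If it is generated by fewer than $n$ sections, it is trivial. Indeed, suitable powers of the sections are elements of the ring without common zeros on the punctured spectrum, so one of them is a unit by Krull's height theorem.

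By Lemma~\ref{even}, the anticanonical bundles on the punctured spectra of $R$ and $R'$ are torsion. By Lemma~\ref{nG}, either $\Hom_{R'}(\omega',R')$ is generated by two elements, or (\ref{restrict}) holds and $\omega^*$ is generated by three. So one of these bundles is trivial, and $R'$ or $R$ is Gorenstein. This is a contradiction.

\emph{Step 3: the case $d\ge5$.} Now (\ref{restrict}) holds. Let $f\in\omega^*$ be general, and put $D=R/f(\omega)$ and $\fb=\omega^*/Rf$. By Lemma~\ref{nG}(1) for $R'$, the ring $D$ has embedding dimension $d$. So it is a singular hypersurface of dimension $d-1\ge4$.

The element $x$ is regular on $\fb$, since $f$ stays injective modulo $x$. So $\fb$ is MCM over $D$ by Lemma~\ref{nG}(2). It is invertible on the punctured spectrum of $D$. For a complete intersection of dimension at least four, the punctured spectrum has trivial Picard group \cite[XI, 3.13]{SGA2}. Hence $\fb\simeq D$, and $\omega^*=Rf+Rg$ for some $g$.

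Let $s$ be a variable and let $R_1$ be the quotient of $R[s]$ by the image of $sg-f:\omega[s]\to R[s]$. Put $A=(R_1)_{(\m,s)}$. If $sp=(sg-f)(w)$ with $p\in R[s]$ and $w\in\omega[s]$, then $s$ divides $w$, because $f$ is injective. So $s$ is regular on $A$. Since $A/sA=D$, the ring $A$ is Cohen-Macaulay of dimension $d$. Since $A/\m A=k[s]_{(s)}$, the element $s$ is not in the square of the maximal ideal. As $D$ is singular, so is $A$.

Let $T=\Omega_D^{d-1}k$. Choose a surjection $R^r\to T$ with kernel $N$, and let $N_A$ be the kernel of the induced map $A^r\to T$. These kernels are MCM over $R$ and $A$ respectively. By (\ref{tw}) with $L=\omega$ and $P=\omega^*$, the map $g_N$ factors through a free module. Outside $V(g(\omega))$ the map $g_N$ is an isomorphism, so there $N$ is a direct summand of a trivial bundle.

For $u=g(w)$, the element $w$ generates $\omega[1/u]$, and thus $R_1[1/u]=R[1/u]$. So on $W=\Spec A\setminus V(g(\omega)A)$ the sheaf of $N_A$ is the pull-back of that of $N$, and is again a direct summand of a trivial bundle. The complement of $W$ is the spectrum of $(R/\tr\omega)[s]_{(\m,s)}$, which has dimension one. Taking sections over $W$, we find that $N_A$ is free.

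Thus $T$ has finite projective dimension over $A$. So does $D=A/sA$, and hence so does $k$. This contradicts the fact that $A$ is singular.
\end{proof}

\section{Some explicit examples}\label{secex}

\begin{Example}
Let $R$ be the local ring at the vertex of a standard graded Cohen-Macaulay algebra, with projective scheme $X$ of positive dimension. The blow-up of the vertex is a line bundle over $X$, so it has isolated singularities only if $X$ is regular. Hence $R$ has finite syzygy type if and only if $X$ is regular and of minimal degree.

In that case $\Ext^d_Y(M^\sharp,-)$ vanishes for every Ulrich module $M$. Proposition~\ref{key} then shows that every $(2d+1)$-st syzygy lies in $\add(R\oplus\Omega^dk)$. This covers all smooth rational normal scrolls, including the example in the introduction.
\end{Example}

\begin{Example}
Let $S$ be any regular local ring with regular system of parameters $\xi_1,\eta_1,\dots,\xi_r,\eta_r,z$, where $r\ge1$. One of these may be the residue characteristic. For $n\ge2$, put
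\[
R=S/(\xi_1\eta_1+\cdots+\xi_r\eta_r-z^n).
\]
The blow-up is regular if $n\le3$. Otherwise it has one singular point, of the same form with $n-2$ in place of $n$. So $R$ has finite Cohen-Macaulay type by Corollary~\ref{gor}.
\end{Example}

\begin{Example}
Theorem~\ref{main} does not extend to dimension one. There, condition (2) describes the analytically unramified Arf rings; see \cite{IK} for finiteness results on their reflexive modules. But $\mathbb C[[x,y]]/(x^3+y^4)$ has finite Cohen-Macaulay type without having minimal multiplicity.
\end{Example}

\end{document}
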